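\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\V{\mathbb{V}}
\newcommand\C{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\ml{\mathcal{L}}
\newcommand\mm{\mathcal{M}}
\newcommand\Mbar{\overline{\mathcal{M}}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\rk{\operatorname{rk}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\bs{\mathbf{s}}
\newcommand\bm{\mathbf{m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Theta functions and the bicanonical curve]{Generalized theta functions, the bicanonical curve and a Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
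The Hodge filtration on a Galois conjugate of Hitchin's connection, for rank two theta functions of odd level $2k+1$, is determined on every curve of genus $\geq 2$. It is governed by an explicit ``Jacobian ring'', the symmetric algebra on the deformations of the curve modulo the $(k+1)$-st powers of the Schiffer variations. The length of this ring is shown to be a Verlinde number. Torelli theorems follow in genus $\geq 3$, and the period image is shown to be a maximal solution of Griffiths transversality.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth connected projective curve of genus $g\geq 2$ over $\C$, with canonical bundle $K$. Let $M(X)$ be the moduli space of semistable rank two bundles on $X$ with trivial determinant, and $\ml$ the ample generator of its Picard group. As $X$ moves in $\mm_g$, the spaces $H^0(M(X),\ml^{\ell})$ form a vector bundle with Hitchin's projectively flat connection \cite{hi}. We fix an integer $k\geq 1$ and put
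$$\ell=2k+1,\qquad m=k+1,\qquad r=2k+3,\qquad n=k(g-1).$$

Since $\ell$ is odd, Hitchin's projective local system is a tensor product. One factor has rank $2^g$ and finite monodromy. The other, the $\SO(3)$ system, is defined over a cyclotomic field. By a theorem of Godfard \cite{go}, each of its Galois conjugates carries a polarized complex variation of Hodge structure. We study the conjugate $\V$ which is realized by conformal blocks of the Virasoro algebra (Section \ref{reform}). Let $F^{\bullet}$ be its Hodge filtration, indexed so that the lowest graded piece is $\gr^0$, and let $\theta_\xi:\gr^p\to\gr^{p-1}$ be the Higgs field in the direction $\xi$.

The bundle $\V$ has a distinguished section $Z$, the class of the vacuum. Let $G_N\subseteq \V$ be the subsheaf generated by the covariant derivatives of $Z$ of order at most $N$.

Put $T=H^1(X,T_X)=H^0(X,K^2)^*$. Evaluation of quadratic differentials at $x\in X$ gives the Schiffer variation $\sigma_x\in T$, defined up to a scalar. The map $x\mapsto[\sigma_x]$ to the space $\PP$ of lines in $T$ is the bicanonical map, and it is an embedding if $g\geq 3$. Define a graded ring
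$$A(X)=\bigoplus_{N\geq 0}A_N=\Sym(T)\big/\big(\sigma_x^{\,k+1}\ :\ x\in X\big).$$

\begin{theorem}\label{ring}
The $G_N$ are subbundles which exhaust $\V$. For every $X$, differentiation of $Z$ induces an isomorphism
$$A(X)\xrightarrow{\ \sim\ }\bigoplus_{N\geq 0}(G_N/G_{N-1})_X .$$
In particular, for every $X$,
$$\dim A(X)=2^{-g}\,h^0(M(X),\ml^{2k+1})=\sum_{j=1}^{m}\Big(\frac{r}{4\sin^2(\pi j/r)}\Big)^{g-1}.$$
\end{theorem}

Let $M'\simeq M(X)$ be the moduli space of semistable rank two bundles with determinant $K$, and $\Theta\subset M'$ the divisor of bundles with a non-zero section. A class $\xi\in T$ defines an extension $0\to\mathcal{O}\to E_\xi\to K\to 0$, so there is a rational map $\PP\dashrightarrow\Theta$.

\begin{theorem}\label{hodge}
The Hodge indices of $\V$ are $0,1,\dots,n$. The following hold at every $X$.
\begin{enumerate}
\item $F^{n-N}=G_N$, and hence $\gr^{n-N}=A_N$, for $0\leq N<n$.
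\item The piece $\gr^0$ contains $A_n$, and $\theta_\xi$ acts on $A_0\oplus\dots\oplus A_{n-1}$ as multiplication by $\xi$.
\item $\dim\gr^0=h^0(M(X),\ml^k)$. If $g\geq 3$, then $\gr^0$ is filtered with graded pieces $A_{n+j}\simeq H^0(\Theta,\ml^{k-j})^*$, $0\leq j\leq k$. The isomorphism for $j=0$ is dual to pull back by $\PP\dashrightarrow\Theta$.
\end{enumerate}
\end{theorem}

Thus $A(X)$ plays the role that the Jacobian ring plays for a hypersurface \cite{gr}. If $n\geq 2$, the variation is of Calabi-Yau type: $F^n$ is a line, and $T\to\Hom(F^n,\gr^{n-1})$ is an isomorphism. By (3), its Griffiths-Yukawa coupling $\theta_\xi^n$ is the evaluation of theta functions of level $k$ at $E_\xi$. For example, if $g=3$ and $k=1$, the Hilbert function of $A(X)$ is $1,6,7,1$ and the Hodge numbers are $1,6,8$.

We apply these theorems to the period map in Section \ref{apps}. For $g\geq 3$, every curve, hyperelliptic or not, is recovered from its infinitesimal variation of Hodge structure, and a very general curve is determined by its period point (Corollary \ref{torelli}). For $n\geq2$, the period image is contained in no larger horizontal submanifold (Corollary \ref{schottky}). For $k\geq 2$, the period map remains an immersion along the whole boundary of the twisted Deligne-Mumford compactification (Corollary \ref{boundary}). By Belkale's theorem on the flatness of the symplectic strange duality \cite[Section 5]{bel}, the $\SO(3)$ system also governs the level one theta functions of $\Sp(4k+2)$, so the results apply to these as well.

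The Hodge \emph{numbers} of $\mathfrak{sl}_2$ conformal blocks are known. They were computed by means of a deformed fusion ring by Godfard \cite{go} and, in genus zero, by Belkale, Fakhruddin and Mukhopadhyay \cite{bfmu}. We rederive the case we need by this method. For $r=5$ and a few small types of pointed curves, Deroin and March\'e \cite{dm} showed that the period map is a complex hyperbolic uniformization. The study of period maps in general is proposed in \cite{go}. The use of the Virasoro singular vector to bound conformal blocks goes back to \cite{bfm}, and the local counterpart of Theorem \ref{ring}, for the vacuum module, is due to Feigin and Frenkel \cite{ff}. Bertram \cite{ber} and Thaddeus \cite{th} described theta functions of level $k$ as hypersurfaces of one particular degree which are singular along a curve. In Theorem \ref{ring} such spaces of hypersurfaces are summed over all degrees, and the level that appears is $2k+1$.

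Our results concern rank two, odd level and one Galois conjugate. We do not prove that the period map is injective at every point, and we do not decide whether the monodromy group is arithmetic.

The proofs of Theorems \ref{ring} and \ref{hodge} rest on three points.
\begin{enumerate}
\item The singular vector of the vacuum module makes $\bigoplus G_N/G_{N-1}$ a quotient of $A(X)$.
\item For $N<n$, Thaddeus's formula for $\dim A_N$ coincides with the formula for the rank of $\gr^{n-N}$. In the remaining degrees his formula does not apply, and we bound $A_N$ using the divisor $\Theta$. The total is at most $\rk\V$, so the quotient map is an isomorphism.
\item The section $Z$ lies in $F^n$. We prove this by moving an auxiliary marked point over a maximally degenerate curve. Griffiths transversality then gives $G_N\subseteq F^{n-N}$, and the ranks agree.
\end{enumerate}

\section{Reformulation in terms of Virasoro blocks}\label{reform}

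The simple Virasoro vertex algebra of central charge $1-3(r-2)^2/r$ is strongly rational. Its simple modules $\mathcal{H}_1,\dots,\mathcal{H}_m$ are self-dual, and $\mathcal{H}_1$ is the vacuum module \cite{wa}. The lowest weight of $\mathcal{H}_s$ is
$$h_s=\frac{(s-1)(s+1-r)}{2r}.$$
For $1\leq s\leq m$ these numbers lie in $\frac1r\mathbb{Z}$ and decrease strictly, and $h_{m-1}-h_m=1/r$. Put $s^+=\min(s+1,m)$. The formula gives $h_{m+1}=h_m$, so $h_{s^+}=h_{s+1}$.

Let $\V_g(s_1,\dots,s_\nu)$ be the bundle of coinvariants on the moduli of $\nu$-pointed curves with tangent vectors at the marked points, and put $\V=\V_g$. In each of these bundles, $Z$ denotes the class of the tensor product of the lowest weight vectors. We recall the facts that we need.

\begin{enumerate}
\item[(V1)] The bundles carry projectively flat connections, are unchanged by adding a point with label $1$, and form a modular functor whose gluing maps are given by sewing \cite{dgt1,dgt2,dw}. On the moduli of curves with a formal coordinate $z$ at a marked point, the connection provides first order operators $\nabla_i$ such that $[L_iv]=\pm\nabla_i[v]$ for constant vectors $v$. The symbol of $\nabla_i$ is the deformation defined by $z^{i+1}\partial_z$.

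\item[(V2)] Call $(a,b,c)$ \emph{admissible} if $a+b+c\geq r$, or if $a+b+c$ is odd and each label is less than the sum of the other two. (These triangle inequalities are automatic in the first case.) For an admissible triple, $\V_0(a,b,c)$ is a line spanned by $Z$. Otherwise it is zero. This is the fusion rule of \cite{wa}, written using the identification of the labels $s$ and $r-s$.

\item[(V3)] Near a nodal curve, with plumbing parameters $q_e$ at the nodes, sewing gives a flat frame in which, up to a common factor,
$$Z=\sum_{\bs}\ \prod_e q_e^{\,h_{\bs(e)}}\,\big(Z_{\bs}+O(q)\big).$$
Here $\bs$ runs over the labelings of the nodes, and the term indexed by $\bs$ lies in the corresponding summand of the gluing isomorphism. The vector $Z_{\bs}$ is the tensor product of the sections $Z$ of the components of the normalization, and $O(q)$ is holomorphic and vanishes at $q=0$ \cite{dgt2,dw}.

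\item[(V4)] In $\mathcal{H}_1$, the vector $L_{-2}^m|0\rangle$ is a linear combination of monomials with fewer than $m$ factors $L_i$ \cite{ff,wa}. In $\V_0(2,a,b,c)$, the section $Z$ satisfies a hypergeometric equation on $\mm_{0,4}$. Its exponent difference at the point where the label $2$ meets the label $s\in\{a,b,c\}$ is $\vartheta_s=1-2s/r$ \cite{bpz}.
\end{enumerate}

\begin{lemma}\label{galois}
As a projective local system, $\V$ is a Galois conjugate of the $\SO(3)$ factor of Hitchin's local system of level $\ell$. In particular $2^g\rk\V=h^0(M(X),\ml^\ell)$.
\end{lemma}
\begin{proof}
Hitchin's connection is the WZW connection \cite{la}, and the modular functor of a strongly rational vertex algebra is determined by its modular category \cite{dw}. For odd $\ell$, the category of $\mathfrak{sl}_2$ at level $\ell$ is the product of its integer spin part and a pointed category of rank two. The latter gives the factor of rank $2^g$. If each label is replaced by the odd one among $s$ and $r-s$, then (V2) becomes the fusion rule of the integer spin part. The ribbon categories with this fusion rule are those obtained from quantum $\mathfrak{sl}_2$ at the primitive $2r$-th roots of unity (\cite{fk}, see \cite[Lemma 4.2]{nwz}), and these are Galois conjugate to one another.
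\end{proof}

Let $\Mbar_{g,\nu}(r)$ be the smooth proper stack of $r$-twisted stable curves. The roots $q_e^{1/r}$ are local equations for its boundary. The bundles $\V_g(s_1,\dots,s_\nu)$ define flat bundles on finite gerbes over these stacks. We suppress the gerbes from the notation. Degrees on curves are therefore rational numbers, and flat bundles have degree zero. The main theorem of \cite{go} gives the following.

\begin{enumerate}
\item[(H)] These flat bundles carry polarized complex variations of Hodge structure, with rational indices, such that the gluing, vacuum and permutation isomorphisms preserve the Hodge structures. These are unique up to shifts of the indices by $\sum_i\delta(s_i)$, where $\delta$ is any rational valued function on the labels with $\delta(1)=0$.
\end{enumerate}

We use the shifts to give each two-point space $\V_0(s,s)$ the index $0$. For an admissible triple, let $\epsilon(a,b,c)$ be the Hodge index of the line $\V_0(a,b,c)$. It is symmetric, and $\epsilon(1,s,s)=0$. The fiber at a maximally degenerate curve then has a basis indexed by the admissible labelings of the dual graph. The Hodge index of a basis vector is the sum of $\epsilon$ over the vertices.

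For $0\leq N<n$, let $c_N$ be the coefficient of $t^N$ in the power series
\begin{equation}\label{cN}
\frac{(1-t^m)^{2n-2N-1}}{(1-t^{m+1})^{2n-2N+1}}\cdot\frac{Q(t)^g}{(1-t)^{3g-3}},\qquad Q(t)=1-r(1-t)t^m-t^r .
\end{equation}
The next two propositions are proved in Sections \ref{numbers} and \ref{vacuumproof} respectively.

\begin{proposition}\label{hodgenumbers}
\begin{enumerate}
\item $\epsilon(2,m,m)=1/2$ and $\epsilon(m,m,m)=k/2$.
\item The Hodge indices of $\V$ lie in $\{0,\dots,n\}$. We have $\rk\gr^{n-N}=c_N$ for $0\leq N<n$, and $\rk\gr^0=h^0(M(X),\ml^k)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{vacuum}
The section $Z$ of $\V$ lies in $F^n$.
\end{proposition}

\section{Schiffer variations and stable pairs}\label{pairs}

Work locally on $\mm_g$. Let $\mathcal{A}$ be the quotient of $\Sym T_{\mm_g}$ by the ideal generated by the $\sigma_x^m$, where $x$ runs over the local sections of the universal curve. The fiber of $\mathcal{A}$ at $X$ is $A(X)$.

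\begin{lemma}\label{onto}
The $G_N$ exhaust $\V$, and differentiation of $Z$ induces a surjection $\mathcal{A}\to\bigoplus_N G_N/G_{N-1}$.
\end{lemma}
\begin{proof}
By its definition, $\bigoplus G_N/G_{N-1}$ is a module over $\Sym T_{\mm_g}$ generated by $Z$. Pull $\V$ back to the moduli of triples $(X,x,z)$, where it is a quotient of the constant bundle with fiber $\mathcal{H}_1$. By (V1),
$$[L_{i_1}\cdots L_{i_N}|0\rangle]=\pm\nabla_{i_1}\cdots\nabla_{i_N}Z .$$
This is a section of $G_N$, so the $G_N$ exhaust $\V$. Its class modulo $G_{N-1}$ is $\pm\xi_{i_1}\cdots\xi_{i_N}\cdot Z$, where $\xi_i\in T$ is the class of $z^{i+1}\partial_z$. The residue pairing of $z^{-1}\partial_z$ with a quadratic differential is its value at $x$, so $\xi_{-2}=\sigma_x$. Hence (V4) gives $\sigma_x^m\cdot Z=0$ in $G_m/G_{m-1}$.
\end{proof}

The dual of $A_N$ is the space of forms of degree $N$ on $T$ which are killed by the $(k+1)$-st derivative in each direction $\sigma_x$. A form is killed by this derivative exactly when it has multiplicity at least $N-k$ at $[\sigma_x]$ (this is the apolarity of \cite{ei}). Therefore, for $g\geq 3$ and $N\geq k$,
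\begin{equation}\label{apolar}
A_N^*=H^0(\PP,\mathcal{I}_X^{N-k}(N))=H^0\big(P,\,NH-(N-k)B\big).
\end{equation}
Here $P$ is the blow-up of $\PP$ along $X$, $H$ is the hyperplane class and $B$ is the exceptional divisor.

\begin{proposition}\label{low}
For every $X$ and $0\leq N<n$, we have $\dim A_N=c_N$.
\end{proposition}
\begin{proof}
If $N\leq k$, both sides equal the coefficient of $t^N$ in $(1-t)^{-(3g-3)}$. This covers $g=2$.

In the other cases we use Thaddeus's formula \cite[Sections 6 and 7]{th}, which reads as follows. Let $\Lambda$ be a line bundle of degree $d\geq 3$, and embed $X$ by $K\Lambda$. For $\mu,\nu\geq 0$ put $h=\mu(d-2)-2\nu$ and $h'=2g-2-d-h$. If $h>2g-2-d$, then $h^0(\mathcal{I}_X^{\nu}(\mu+\nu))$ is the coefficient of $t^{\mu+\nu}$ in
$$\frac{(1-t^{\mu+2})^{-h-1}(1-t^{\mu+1})^{-h'-1}}{(1-t)^{d+g-1}}\Big(1-(2\mu+3)(1-t)t^{\mu+1}-t^{2\mu+3}\Big)^g .$$
Take $\Lambda=K$, $\mu=k$ and $\nu=N-k$. Then $h=-h'=2n-2N$, the hypothesis becomes $N<n$, and the series is \eqref{cN}.
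\end{proof}

\begin{proposition}\label{high}
For every $X$,
$$\sum_{j\geq 0}\dim A_{n+j}\leq h^0(M(X),\ml^k).$$
If $g\geq 3$, there are injections $A_{n+j}^*\to H^0(\Theta,\ml^{k-j})$ for all $j\geq 0$, and equality holds exactly when they are all bijective.
\end{proposition}
\begin{proof}
If $g=2$, then $n=k$ and the bicanonical image is a conic. The space $A_{k+j}^*$ consists of the forms of degree $k+j$ divisible by the $j$-th power of its equation. The sum is therefore $\sum_{j=0}^k\binom{k-j+2}{2}=\binom{k+3}{3}$. This equals $h^0(M(X),\ml^k)$, because $M(X)=\PP^3$.

Let $g\geq 3$. By \cite{dn}, $M'$ is locally factorial, its Picard group is generated by $\ml$, and its dualizing sheaf is $\ml^{-4}$. It has rational singularities, so $H^1(M',\ml^i)=0$ for $i\geq-3$ by Kodaira vanishing. For $\alpha\in\operatorname{Pic}^0(X)$, the locus
$$\Theta_\alpha=\{E: H^0(E\otimes\alpha)\neq 0\}$$
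is a divisor in $|\ml|$. It follows that $\Theta=\Theta_{\mathcal{O}}$ is integral and Cohen-Macaulay, and that
\begin{equation}\label{telescope}
\sum_{j\geq 0}h^0(\Theta,\ml^{k-j})=h^0(M',\ml^k).
\end{equation}

By \cite{th}, $P$ is isomorphic in codimension one to a smooth projective variety $P'$ which is a fine moduli space of pairs $(E,\phi)$. Here $E$ is semistable with determinant $K$, and $\phi$ is a non-zero section of $E$. All pairs with $E$ stable occur, and on the open set common to $\PP$ and $P'$ the point $\xi$ corresponds to $E_\xi$. We keep the notation $H$ and $B$ for the corresponding classes on $P'$, so \eqref{apolar} holds with $P'$ in place of $P$. Let $\pi:P'\to\Theta$ be the map which forgets $\phi$.

Let $\Theta^\circ\subseteq\Theta$ be the open set where $E$ is stable and $h^0(E)=1$, and put $U=\pi^{-1}(\Theta^\circ)$. The map $U\to\Theta^\circ$ is an isomorphism. Indeed $\Theta^\circ$ is reduced, so the spaces $H^0(E)$ form a line bundle in any \'etale local universal family, and this gives the inverse map.

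We claim that $\Theta-\Theta^\circ$ has codimension at least two in $\Theta$. Both $P'$ and $\Theta$ have dimension $3g-4$, and the fiber of $\pi$ over a stable bundle is $\PP H^0(E)$. So the stable bundles with $h^0\geq 2$ form a set of dimension at most $3g-6$. The strictly semistable points of $\Theta$ are the classes $L\oplus KL^{-1}$ with $\deg L=g-1$ and $h^0(L)>0$. These form a set of dimension $g-1\leq 3g-6$, and the claim follows. Since $\Theta$ is Cohen-Macaulay,
\begin{equation}\label{hartogs}
H^0(U,\pi^*\ml^i)=H^0(\Theta,\ml^i)\quad\text{for all }i\in\mathbb{Z}.
\end{equation}

It remains to compute $H$ and $B$ on $U$. For $\alpha\in\operatorname{Pic}^0(X)$ and $\xi\in T$, let $\delta_\alpha(\xi)$ be the determinant of the pairing
$$H^0(K\alpha)\otimes H^0(K\alpha^{-1})\to H^0(K^2)\xrightarrow{\ \xi\ }\C .$$
It is a form of degree $\rho$, where $\rho=g$ if $\alpha$ is trivial and $\rho=g-1$ otherwise. The pairing defined by $\sigma_x$ has rank at most one. For general points $x_1,\dots,x_\rho$, the value $\delta_\alpha(\sum t_i\sigma_{x_i})$ is a non-zero multiple of $t_1\cdots t_\rho$. So $\delta_\alpha$ has multiplicity exactly $\rho-1$ along $X$. The strict transform $D_\alpha\subset P'$ of its divisor thus has class $\rho H-(\rho-1)B$.

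The pairing is the connecting map $H^0(K\alpha)\to H^1(\alpha)$ of $E_\xi\otimes\alpha$. Therefore $h^0(E)\geq 2$ along $D_{\mathcal{O}}$, and $D_{\mathcal{O}}$ does not meet $U$. For non-trivial $\alpha$, the divisors $D_\alpha$ and $\pi^*\Theta_\alpha$ agree away from $B$. A semistable bundle of rank two does not lie on $\Theta_\alpha$ for general $\alpha$ \cite{ra}. So for general $\alpha$ the divisor $B$ is not a component of $\pi^*\Theta_\alpha$, and $\pi^*\ml=(g-1)H-(g-2)B$. For $N=n+j$ we obtain
$$NH-(N-k)B=(k-j)\,\pi^*\ml+jD_{\mathcal{O}} .$$
By \eqref{apolar} and \eqref{hartogs}, restriction to $U$ embeds $A_{n+j}^*$ in $H^0(\Theta,\ml^{k-j})$. Now apply \eqref{telescope}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ring}]
Propositions \ref{low}, \ref{high} and \ref{hodgenumbers} give $\dim A(X)\leq\rk\V$ for every $X$. The coherent sheaf $\bigoplus G_N/G_{N-1}$ has generic rank $\rk\V$, so all its fibers have at least this dimension. By Lemma \ref{onto}, these fibers are quotients of the $A(X)$. Hence the quotient maps are isomorphisms and the fiber dimension is constant. Since the base is reduced, each $G_N/G_{N-1}$ is locally free, and so the $G_N$ are subbundles. The dimension formula follows from Lemma \ref{galois} and the Verlinde formula.
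\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
By Proposition \ref{vacuum} and Griffiths transversality, $G_N\subseteq F^{n-N}$. For $N<n$ both are subbundles of rank $c_0+\dots+c_N$, so they are equal. This gives (1). It also gives (2), because $\gr^0=\V/G_{n-1}$ and both $\theta_\xi$ and multiplication by $\xi$ are induced by the connection. The proof of Theorem \ref{ring} shows that equality holds in Proposition \ref{high}, which gives (3). In particular $A_n\neq0$, so $A_N\neq 0$ for all $N\leq n$, and all the indices $0,\dots,n$ occur.
\end{proof}

\section{The proof of Proposition \ref{vacuum}}\label{vacuumproof}

We use the following description of the four-point spaces, which is verified in Section \ref{numbers}. The \emph{vacuum line} of $\V_0(2,a,b,c)$ is the line subbundle over $\Mbar_{0,4}(r)$ which is generically spanned by $Z$.

\begin{lemma}\label{four}
Suppose $\mathbb{U}=\V_0(2,a,b,c)$ is non-zero, and put $d=(a+b+c-r)/r$.
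\begin{enumerate}
\item If $d\leq 0$, then $\mathbb{U}$ has a single Hodge index. In particular it is unitary, and so semistable of degree zero.
\item If $d>0$, then $\mathbb{U}$ has rank two and two consecutive Hodge indices. The upper Hodge line is the vacuum line, and it has degree $d$. At the point where the label $2$ meets the label $s$, its fiber is the summand in which the node has label $s^+$.
\end{enumerate}
\end{lemma}

We first treat curves with two extra marked points.

\begin{lemma}\label{twopoints}
The section $Z$ of $\V_g(2,2)$ lies in $F^{n+1}$.
\end{lemma}
\begin{proof}
Let $p$ be the largest index such that $Z$ lies in $F^p$ everywhere. The image of $Z$ in $\gr^p$ is then not identically zero. We show that $p=n+1$.

Take a connected trivalent graph of genus $g$ without loops, and attach a leg at the midpoint of one edge. Call the result $\Gamma$, and let $(C_0,y)$ be the stable one-pointed curve with dual graph $\Gamma$ and rational components. Smooth it over a disc, with plumbing parameters $q_e=\gamma_e\tau^r$ and general constants $\gamma_e$. Let $\mathcal{C}$ be the total space, with $r$-th roots extracted at the nodes and along the section $y$. Near a node it has the form $\zeta\zeta'=\tau$, so its special fiber is reduced. A point $x\in\mathcal{C}$ defines a curve with the two marked points $x$ and $y$. We pull $\V_g(2,2)$ back by the resulting map $\mathcal{C}\to\Mbar_{g,2}(r)$.

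For a vertex $v$ of $\Gamma$, the component $C_v$ of the special fiber is a copy of $\Mbar_{0,4}(r)$. Over it, the gluing isomorphism is a decomposition of variations of Hodge structure
$$\V_g(2,2)|_{C_v}=\bigoplus_{\bs}\mathbb{U}_{v,\bs}.$$
Here $\bs$ runs over the labelings of the edges of $\Gamma$, the leg having label $2$. If $a,b,c$ are the labels at $v$, then $\mathbb{U}_{v,\bs}$ is $\V_0(2,a,b,c)$ tensored with the three-point spaces of the other vertices. Put $d_v(\bs)=(a+b+c-r)/r$. Let $\bm$ be the labeling which is $m$ on every edge. Then $d_v(\bm)>0$, and $d_v(\bs)\leq d_v(\bm)$, with equality only if $\bs$ is $m$ on all edges at $v$.

Since $h_m$ is the smallest weight, (V2) and (V3) show that $Z$, divided by its leading monomial, spans a line subbundle $\mathcal{Z}$ near the special fiber. (At $x=y$ the leading term has the label $2^+$ on the new node, and $(2^+,m,m)$ is admissible.) The restriction $\mathcal{Z}|_{C_v}$ is the vacuum line of $\mathbb{U}_{v,\bm}$, so it has degree $d_v(\bm)$. The map $\mathcal{Z}\to\gr^p$ is non-zero on $\mathcal{C}$, because the $\gamma_e$ are general. Dividing it by the largest possible power of $\tau$, we obtain a map $f:\mathcal{Z}\to\gr^p$ which is non-zero on the special fiber.

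Choose $v$ and $\bs$ such that the component
$$f_{v,\bs}:\mathcal{Z}|_{C_v}\to\gr^p\mathbb{U}_{v,\bs}$$
is non-zero. By Lemma \ref{four}, the target is semistable of degree zero, or else $d_v(\bs)>0$ and the target is a line bundle of degree $\pm d_v(\bs)$. Comparing degrees, we find that $\bs$ is $m$ on all edges at $v$, and that $f_{v,\bs}$ is an isomorphism onto the vacuum line of $\mathbb{U}_{v,\bs}$.

Let $e$ be an edge joining $v$ to $v'$. The fiber of $\V_g(2,2)$ at the corresponding node has a basis indexed by the admissible labelings of $\Gamma$ with $e$ subdivided by the leg of $x$. By Lemma \ref{four}, the vacuum line of $\mathbb{U}_{v,\bs}$ is spanned there by the labeling which is $m$ on both halves of $e$ and agrees with $\bs$ elsewhere. So $f$ has a non-zero component along this basis vector. On the side of $C_{v'}$, the same vector belongs to $\mathbb{U}_{v',\bs}$. Hence $f_{v',\bs}\neq0$, and the argument can be repeated at $v'$.

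Since $\Gamma$ is connected, $\bs=\bm$. Thus $p$ is the Hodge index of a basis vector with $2g-2$ vertices of type $(m,m,m)$ and two of type $(2,m,m)$. By Proposition \ref{hodgenumbers}(1), $p=k(g-1)+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vacuum}]
Fix a smooth curve $X$, and let the two points of Lemma \ref{twopoints} collide. The limit is $X$ with a rational tail. Let $q$ be the plumbing parameter of its node. The node can have the label $2^+$ or $1$, with weights $h_3=4/r-1$ and $0$ respectively. The summand with label $1$ is $\V_0(2,2,1)\otimes\V_X$. It is isomorphic to $\V_X$ with no shift of the Hodge filtration, since $\epsilon(2,2,1)=0$.

Write $Z_X$ for the value at $X$ of the section $Z$ of $\V$. By (V3), a multiple of the section $Z$ of $\V_g(2,2)$ has, in a flat frame, the form
$$\widetilde Z(q)=f_1(q)+q^{1-4/r}f_2(q),$$
where $f_1$ and $f_2$ are holomorphic and $f_2(0)=Z_X$. By Lemma \ref{twopoints} and Griffiths transversality, $q^{4/r}\,d\widetilde Z/dq$ lies in $F^n$. It tends to $(1-4/r)Z_X$ as $q\to 0$. The Hodge filtration extends over $q^{1/r}=0$ by (H), and $r\neq 4$. Therefore $Z_X\in F^n\V_X$.
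\end{proof}

\section{Application to the Torelli problem}\label{apps}

Over Teichm\"uller space $\mathcal{T}_g$, the connection identifies the projectivized fibers of $\V$ with a fixed projective space $\PP(V)$. The line $F^n$ defines a holomorphic map $\Phi:\mathcal{T}_g\to\PP(V)$. By Lemma \ref{galois}, the monodromy is defined over $\overline{\mathbb{Q}}$. Fix such a structure on $V$, and let $\Pi=\operatorname{PGL}(V_{\overline{\mathbb{Q}}})$. This is a countable group containing the monodromy.

\begin{corollary}\label{torelli}
The map $\Phi$ is an immersion. If $g\geq 3$, the following hold.
\begin{enumerate}
\item For every $X$, the set $\{[\xi]\in\PP:\theta_\xi^{k+1}(F^n)=0\}$ is the bicanonical model of $X$.
\item Let $X\in\mathcal{T}_g$ lie outside a certain countable union of nowhere dense, locally closed analytic subsets. If $Y\in\mathcal{T}_g$ and $\Phi(Y)\in\Pi\cdot\Phi(X)$, then the curves $X$ and $Y$ are isomorphic.
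\end{enumerate}
\end{corollary}
\begin{proof}
The differential of $\Phi$ is the map $T=A_1\to \Hom(G_0,G_1/G_0)$, which is injective by Theorem \ref{ring}.

For $g\geq 3$ we have $k+1\leq n$. By Theorem \ref{hodge}, $\theta_\xi^{k+1}(F^n)=0$ if and only if $\xi^{k+1}=0$ in $A_{k+1}$. By \eqref{apolar}, this means that every form of degree $k+1$ which vanishes on $X$ vanishes at $\xi$. The bicanonical curve has degree $4g-4\geq 2g+2$, so it is cut out by quadrics \cite{sd}. This proves (1).

For (2), cover $\mathcal{T}_g$ by countably many open sets $U_i$ on which $\Phi$ is an embedding. For $\gamma\in\Pi$ and indices $i,j$, the set $\{X\in U_i:\gamma\Phi(X)\in\Phi(U_j)\}$ is locally closed and analytic. We discard the non-interior points of all these sets. Suppose $X$ has not been discarded and $\gamma\Phi(X)=\Phi(Y)$. Then $\gamma$ carries the germ of $\Phi$ at $X$ onto the germ of $\Phi$ at $Y$. The $G_N$ are the osculating spaces of these germs. So $\gamma$ induces an isomorphism of the tangent spaces at $X$ and $Y$ which identifies the kernels of the two maps $\Sym^{k+1}T\to G_{k+1}/G_k$. By the previous paragraph, it identifies the two bicanonical curves.
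\end{proof}

\subsection{Relation to the Schottky problem}
Jacobians of genus at least four form a proper subvariety of Siegel space, and Griffiths transversality imposes no condition there. For $\V$, transversality alone prevents the period image from being enlarged. The same is known for most hypersurfaces \cite{cd}.

\begin{corollary}\label{schottky}
Let $n\geq 2$. A germ of horizontal submanifold of the period domain which contains the germ of the period map at a point of $\mathcal{T}_g$ is equal to that germ.
\end{corollary}
\begin{proof}
The tangent space of a horizontal submanifold is a commuting subspace of $\bigoplus_p\Hom(\gr^p,\gr^{p-1})$. Suppose $\eta$ commutes with all the $\theta_\xi$. Since $\gr^{n-1}=A_1=T$, there is a $\xi$ such that $\eta-\theta_\xi$ kills $\gr^n$. The pieces $\gr^p$ with $p\geq 1$ are generated from $\gr^n$ by the Higgs field, so $\eta-\theta_\xi$ kills them all. As $\gr^{-1}=0$, we get $\eta=\theta_\xi$. The two germs therefore have the same dimension.
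\end{proof}

\subsection{Stable curves}
The next statement extends to all genera the local isomorphism which underlies the uniformizations of \cite{dm}.

\begin{corollary}\label{boundary}
Let $k\geq 2$. The Higgs field induces an isomorphism
$$T_{\Mbar_g(r)}\xrightarrow{\ \sim\ }\Hom(F^n,\gr^{n-1})$$
over all of $\Mbar_g(r)$.
\end{corollary}
\begin{proof}
By Theorem \ref{hodge}, the map is an isomorphism over $\mm_g$. So its determinant vanishes on a union of boundary divisors. Each boundary divisor contains a maximally degenerate curve, and it is enough to check injectivity at such a curve.

There the $\tau_e=q_e^{1/r}$ are local coordinates. Let $\bm-e$ be the labeling which is $m-1$ on the edge $e$ and $m$ elsewhere. It is admissible, because its vertex sums are at least $3m-2\geq r$. Since $h_{m-1}-h_m=1/r$, (V3) shows that $F^n$ is spanned by
$$Z_{\bm}+\sum_e\tau_eZ_{\bm-e}+O(\tau^2).$$
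The vectors $Z_{\bm}$ and $Z_{\bm-e}$ are linearly independent by (V2). This gives the injectivity.
\end{proof}

\section{A verification of the Hodge numbers}\label{numbers}

This section uses only (V1)--(V4) and (H).

\begin{proof}[Proof of Lemma \ref{four}]
By (V2), the triple $(2,s,s')$ is admissible exactly when $s'=s^+$ or $s'=s-1\geq 1$. So $\rk\mathbb{U}\leq 2$, and the rank is two if $d>0$. If the rank is one, there is nothing more to prove. Assume that it is two.

By (V3), near the boundary point where $2$ meets $s$, the section $Z$ has non-zero components in both summands, with different exponents. The summand $s^+$ gives the leading term, and so it is the fiber of the vacuum line $\mathcal{Z}$. The two components of $Z$ in a flat frame are independent solutions of the hypergeometric equation of (V4). Their Wronskian is a section of $\det\mathbb{U}\otimes\mathcal{Z}^{-2}\otimes\Omega^1(\log)$. It has no zeros on $\mm_{0,4}$, and it vanishes to the orders $\vartheta_a,\vartheta_b,\vartheta_c$ at the boundary. The sheaf $\Omega^1(\log)$ has degree one, so
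$$\deg\mathcal{Z}=\tfrac12(1-\vartheta_a-\vartheta_b-\vartheta_c)=d .$$

Recall that a variation with a single Hodge index is unitary. If there are two indices, the upper Hodge line has degree $\geq 0$, with equality exactly when it is flat.

Suppose $d>0$. Then $\mathbb{U}$ is not semistable, so there are two indices. The quotient by the upper Hodge line has degree $\leq 0$, so $\mathcal{Z}$ is the upper Hodge line. It is not flat, so the indices are consecutive. This proves (2).

Suppose $d\leq0$. The triple $(a-1,b,c)$ is admissible, so its sum is not $r-1$, and $d\neq0$. The triple $(a^+,b,c)$ is admissible, so $a<b+c$. The same holds after permuting $a,b,c$. In terms of the $\vartheta_s\in(0,1)$, these conditions read
$$\vartheta_a+\vartheta_b+\vartheta_c>1,\qquad \vartheta_b+\vartheta_c-\vartheta_a<1\quad\text{and its permutations.}$$
Hence there is a spherical triangle with angles $\pi\vartheta_a,\pi\vartheta_b,\pi\vartheta_c$. By Schwarz's description of the hypergeometric equation, the projective monodromy is generated by the rotations about its vertices through twice these angles. So $\mathbb{U}$ is unitary and irreducible. An upper Hodge line would then have degree zero and be flat, which is impossible. This proves (1).
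\end{proof}

\begin{proof}[Proof of Proposition \ref{hodgenumbers}]
Apply Lemma \ref{four} to $\V_0(2,2,s,s)$ for $2\leq s\leq m$. At a point where $2$ meets $s$, the two summands have indices $2\epsilon(2,s,s^+)$ and $2\epsilon(2,s-1,s)$. These are equal for $s<m$. For $s=m$ the first exceeds the second by one. Starting from $\epsilon(2,1,2)=0$, we obtain
$$\epsilon(2,s,s+1)=0\quad(s<m),\qquad \epsilon(2,m,m)=\tfrac12 .$$

For $w>0$, let $R_w$ be the space with orthonormal basis $\phi_1,\dots,\phi_m$ and product
$$\phi_a\phi_b=\sum_{c\,:\,(a,b,c)\text{ admissible}}w^{2\epsilon(a,b,c)}\phi_c .$$
The product is associative, because the Hodge numbers of the four-point spaces are the same at all boundary points. This is the deformed fusion ring of \cite{go,bfmu}. With $\phi_0=0$, we have
$$\phi_2\phi_s=\phi_{s-1}+\phi_{s+1}\quad(s<m),\qquad \phi_2\phi_m=\phi_{m-1}+w\phi_m .$$
So $R_w$ is generated by $\phi_2$, which acts by a Jacobi matrix. Its $m$ characters are
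$$\phi_s\mapsto[s]=\frac{y^s-y^{-s}}{y-y^{-1}},\qquad\text{where}\quad[m+1]=w\,[m].$$
Put $\Omega=\sum_{s=1}^m[s]^2$. Summing over the labelings of a trivalent graph, as in the usual derivation of the Verlinde formula, gives
\begin{equation}\label{hodgepoly}
\sum_p w^{2p}\,\rk\gr^p\V_g(s_1,\dots,s_\nu)=\sum_{\text{characters}}\Omega^{g-1}\,[s_1]\cdots[s_\nu].
\end{equation}

Let $w\to\infty$. By interlacing, $m-1$ of the eigenvalues of $\phi_2$ stay in $[-2,2]$. Since $\Omega\geq 1$, their terms in \eqref{hodgepoly} stay bounded. The remaining character has $y\sim w$, so $[m]\sim w^k$ and $\Omega\sim w^{2k}$. For $\V_0(m,m,m)$ this gives $w^{2\epsilon(m,m,m)}\sim w^k$, which completes the proof of (1).

Let $H(w)$ be the sum \eqref{hodgepoly} for $\V$. The structure constants of $R_w$ are polynomials in $w$, so $H$ is a polynomial. It is even, because $\phi_s\mapsto(-1)^{s-1}\phi_s$ identifies $R_w$ with $R_{-w}$. The ring $R_0$ is the fusion ring of $\mathfrak{sl}_2$ at level $k$. Hence the Hodge indices of $\V$ are non-negative integers, and $\rk\gr^0=H(0)=h^0(M(X),\ml^k)$.

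For the unbounded character, put $t=y^{-2}$, $u=w^{-2}$ and $\beta=(1-t^m)/(1-t^{m+1})$. The relation $[m+1]=w[m]$ gives $u=t\beta^2$, so $t$ and $u$ are both local coordinates at $0$. Summing the geometric series in $\Omega$, and differentiating $\log u$, we find
$$u^k\,\Omega=\frac{\beta^{2k}\,Q(t)}{(1-t)^3},\qquad \frac{du}{u}=\frac{Q(t)}{(1-t^m)(1-t^{m+1})}\,\frac{dt}{t}.$$
As $u\to0$,
$$\sum_p u^{n-p}\,\rk\gr^p=u^nH(w)=(u^k\Omega)^{g-1}+O(u^n).$$
The right hand side is bounded, so no index exceeds $n$. For $0\leq N<n$ we get
\begin{align*}
\rk\gr^{n-N}&=\operatorname*{Res}_{u=0}\ u^{-N}(u^k\Omega)^{g-1}\,\frac{du}{u}\\
&=\operatorname*{Res}_{t=0}\ \frac{\beta^{2n-2N}\,Q(t)^g}{t^N(1-t)^{3g-3}(1-t^m)(1-t^{m+1})}\,\frac{dt}{t}.
\end{align*}
By \eqref{cN}, the last residue is $c_N$.
\end{proof}

\end{document}
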